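\documentclass[11pt,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[$\Gamma$-limit of viscous control costs for $2\times2$ systems]{On the $\Gamma$-limit of viscous control costs for genuinely nonlinear $2\times 2$ systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the vanishing viscosity limit of the cost of forcing a system of two conservation laws along a prescribed trajectory. For every strictly hyperbolic, genuinely nonlinear system with a convex entropy, and for trajectories of small oscillation, the functionals
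\begin{align*}
E_\e(u)=\frac1{4\e}\int \eta''(u)H\cdot H,\qquad \partial_tu+\partial_xf(u)=\e\partial_x^2u+\partial_xH,
\end{align*}
$\Gamma$-converge to the positive part of the entropy production. This is the analogue for systems of the Jensen--Varadhan rate function. The upper bound holds for every finite-entropy solution, with no assumption of bounded variation and no separation between entropic and non-entropic shocks. The proof uses neither a comparison principle nor the stability of entropy solutions. It rests on an $L^4$--$H^1$ approximation estimate which is linear in the entropy production, and on a linear corrector built along characteristics.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a system of two conservation laws
\begin{align}\label{eq:cl}
\partial_tu+\partial_xf(u)=0,\qquad u(t,x)\in\R^2,
\end{align}
near the state $u=0$. The flux is smooth, $Df$ has eigenvalues $\lambda_1<\lambda_2$, and both fields are genuinely nonlinear. We fix Riemann invariants $w_1,w_2$ with
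\begin{align*}
\nabla w_i\,Df=\lambda_i\nabla w_i,\qquad w_i(0)=0,\qquad \partial_{w_i}\lambda_i(0)=1,
\end{align*}
and a small closed square $\mathcal V$ centered at the origin in these coordinates. An entropy pair is a smooth pair $(\phi,\psi)$ on $\mathcal V$ with $\nabla\psi=\nabla\phi\,Df$, and its production is
\begin{align*}
\mu_\phi=\partial_t\phi(u)+\partial_x\psi(u).
\end{align*}
We assume that one pair $(\eta,q)$ has a positive definite Hessian $\eta''$, and we write $\mu=\mu_\eta$. After a translation of $u$, this covers isentropic gas dynamics and the shallow water equations away from vacuum.

\subsection*{Finite-entropy solutions}

A weak solution of \eqref{eq:cl} in an open set is a \emph{finite-entropy solution} if there is a Radon measure $\nu$ such that
\begin{align}\label{eq:nu}
|\mu_\phi|\le\|\phi\|_{C^2(\mathcal V)}\,\nu\qquad\text{for every entropy }\phi.
\end{align}
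We always take the smallest such $\nu$. These solutions may contain non-entropic shocks, and they need not have bounded variation.

They arise from a control problem. For an open set $\Omega\subset\R^2$ and $\partial_xu\in L^2_{loc}(\Omega)$, let
\begin{align}\label{eq:Ee}
E_\e(u)=\inf\Big\{\frac1{4\e}\int_\Omega\eta''(u)H\cdot H\ :\ \partial_tu+\partial_xf(u)=\e\partial_x^2u+\partial_xH\Big\},
\end{align}
and let $E_\e(u)=+\infty$ for all other $u$. The weight $\eta''$ is the one imposed by the Einstein relation. Jensen and Varadhan \cite{jensen,varadhan} proposed the positive part of the entropy production as the large deviation cost of a weak solution for asymmetric exclusion. The functional \eqref{eq:Ee} is the continuum version of that problem, introduced for scalar equations in \cite{bbmn,mariani,poliakovsky}. Its expected $\Gamma$-limit is
\begin{align*}
E_0(u)=\begin{cases}\mu_+(\Omega)&\text{if $u$ is a finite-entropy solution in $\Omega$,}\\ +\infty&\text{otherwise.}\end{cases}
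\end{align*}

\subsection*{The upper bound problem}

The lower bound follows from the entropy balance. The difficulty is to approximate a given finite-entropy solution at the cost $E_0(u)$.

For scalar equations, this was done in \cite{poliakovsky} for $BV$ solutions, and in \cite{bbmn} when the positive and negative parts of the production are well separated. To remove the separation, Contreras Hip and Lamy \cite{ch-lamy} asked for estimates that are homogeneous in $\mu_+$, so that they can be summed over small regions. They proved such an estimate around shocks; see also \cite{lamy-otto,ch-lamy-marconi}. For the totally asymmetric exclusion process, the matching bound was obtained in \cite{quastel-tsai} from exact formulas.

Systems present a further obstacle. The construction of \cite{bbmn} lets the viscous equation evolve freely where $\mu\le0$, and identifies the limit by Kru\v zkov's theorem. For systems there is no comparison principle, and the stability theory of \cite{bianchini-bressan} requires small total variation. We know of no published upper bound for systems beyond the $BV$ setting.

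\subsection*{$\Gamma$-convergence for $2\times2$ systems}

Our main result identifies the $\Gamma$-limit for all trajectories of small oscillation.

\begin{theorem}\label{t:main}
There is $d_0>0$, depending only on the system, such that the following holds on every bounded convex open set $\Omega\subset\R^2$. Let
$\mathcal X=\{u\in L^\infty(\Omega;\R^2):\|u\|_\infty<d_0\}$.
\begin{enumerate}
\item[(i)] If $\e\to0$ along a sequence, $u_\e\in\mathcal X$ and $E_\e(u_\e)\le C$, then a subsequence converges in $L^1(\Omega)$. Every limit $u$ is a finite-entropy solution, and $E_0(u)\le\liminf E_\e(u_\e)$ along that subsequence.
\item[(ii)] For every $u\in\mathcal X$ there are $u_\e\in\mathcal X$ with $u_\e\to u$ in $L^1(\Omega)$ and
\begin{align*}
\limsup_{\e\to0}E_\e(u_\e)\le E_0(u).
\end{align*}
\end{enumerate}
Hence $E_\e$ $\Gamma$-converges to $E_0$ on $\mathcal X$ for the $L^1$ distance.
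\end{theorem}

\begin{remark}
A solution satisfying all convex entropy inequalities is a finite-entropy solution, because $C\eta\pm\phi$ is convex for large $C$. Thus every entropy solution in $\mathcal X$ is a limit of viscous solutions driven by controls of vanishing cost. Bounded solutions of Burgers' equation satisfying \eqref{eq:nu} are also covered: take two uncoupled equations and rescale.
\end{remark}

\begin{remark}
Smallness is required in $L^\infty$ only. We do not treat large oscillations, degenerate viscosity matrices, or prescribed initial and boundary values, and we make no probabilistic claim.
\end{remark}

The proof needs to know where the entropy production is located. We call \emph{graph} a set $\Gamma=\{(t,\gamma(t))\}$, where $t$ ranges over an interval and $|\dot\gamma|\le S:=1+\max_{\mathcal V}(|\lambda_1|+|\lambda_2|)$.

\begin{theorem}\label{t:structure}
Let $u$ be a finite-entropy solution with $|u|\le d_0$.
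\begin{enumerate}
\item[(i)] Along every compact graph $\Gamma$ there are traces $u_\pm(t)$ such that
\begin{align*}
\lim_{\rho\to0}\int\!\!\int_0^1|u(t,\gamma(t)\pm\rho y)-u_\pm(t)|\,dy\,dt=0.
\end{align*}
They satisfy the Rankine--Hugoniot condition, and $\mu_\phi\llcorner\Gamma=([\psi]-\dot\gamma[\phi])\,dt$, where brackets denote jumps.
\item[(ii)] The measure $\nu$ is concentrated on countably many graphs.
\end{enumerate}
\end{theorem}

For entropy solutions, part (i) is due to Talamini \cite{talamini}, after the scalar result of Vasseur \cite{vasseur}. We follow their strategy of a blow-up and a Liouville theorem in a half-plane. Part (ii) was proved for Burgers' equation by Marconi \cite{marconi}, and for isentropic gas dynamics with $\gamma=3$ in \cite{amt}. We prove both parts in the form needed here.

The upper bound has two new ingredients. The first, Proposition~\ref{p:approx}, gives smooth functions $u^\tau$ such that, locally,
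\begin{align*}
\limsup_{\tau\to0}\int\Big(\tau|\nabla u^\tau|^2+\frac1\tau|u-u^\tau|^4\Big)\le C\int d\nu .
\end{align*}
Moreover, the part of $\nu$ carried by given shocks contributes only at distance $O(\tau)$ from them. This is a homogeneous estimate in the sense of \cite{ch-lamy}. It cannot be obtained by mollifying at one scale, since a wave of amplitude $\delta$ has to be smoothed at scale $\tau/\delta$. We prove it by induction on $\tau$, in tubes that follow the characteristics of $u^\tau$.

The functions $u^\tau$ are not approximate solutions. The second ingredient, Lemma~\ref{l:corrector}, repairs this by solving a scalar parabolic equation in each tube. The resulting cost is small wherever $\nu$ is small. It then remains to insert viscous profiles along finitely many shocks, as in the $BV$ constructions \cite{conti-delellis,poliakovsky}.

\subsection*{Outline}

Section~\ref{s:entropies} introduces the entropies and profiles that we use. Theorem~\ref{t:structure} is proved in section~\ref{s:structure}, the approximation estimate in section~\ref{s:approx}, and Theorem~\ref{t:main} in section~\ref{s:main}.

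\section{Entropies and viscous profiles}\label{s:entropies}

From now on $|u|\le d_0$, and $d_0$ will be decreased finitely many times. The constants $c,C$, and those implied by $\lesssim$, $\approx$ and $O(\cdot)$, do not depend on $d_0$. Points are written $z=(t,x)$. Distances in the plane are measured in the maximum norm, and $B_\rho(z)$ is an open square.

Entropy pairs are the solutions of $\partial_{w_i}\psi=\lambda_i\partial_{w_i}\phi$, $i=1,2$. Eliminating $\psi$ gives a linear hyperbolic equation whose characteristics are the coordinate lines. Hence $\phi$ can be prescribed on one horizontal and one vertical line of $\mathcal V$, and these data determine it.

We use the singular entropies of Perthame and Tzavaras \cite{perthame-tzavaras}. Fix a family $i$, write $w=w_i$ and $\lambda=\lambda_i$, and let $w^\perp$ be the other invariant. For a level $\xi$, let $(\eta_\xi,q_\xi)$ be the pair that vanishes on $\{w=\xi\}$ and satisfies $\eta_\xi=w-\xi$ on $\{w^\perp=0\}$. Define the entropy pair
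\begin{align*}
(\Theta_\xi,\Theta_\xi V_\xi)=-\partial_\xi(\eta_\xi,q_\xi).
\end{align*}
On $\{w^\perp=0\}$ we have $\Theta_\xi=1$ and $V_\xi=\lambda|_{w=\xi}$. Therefore, for $|u|,|\xi|\lesssim d_0$,
\begin{align}\label{eq:Theta}
\Theta_\xi=1+O(d_0),\qquad\partial_\xi V_\xi=1+O(d_0),\qquad V_\xi=\lambda\ \text{ on }\{w=\xi\}.
\end{align}
The last identity holds because $\Theta_\xi=\partial_w\eta_\xi$ and $\Theta_\xi V_\xi=\partial_wq_\xi$ on $\{w=\xi\}$. It shows that, for smooth $g$,
\begin{align}\label{eq:superpose}
(\phi,\psi)=\int_{\xi_0}^wg(\xi)\,(\Theta_\xi,\Theta_\xi V_\xi)\,d\xi
\end{align}
is an entropy pair, with $\|\phi\|_{C^2}\lesssim\|g\|_{C^1}$. The Lipschitz pairs
\begin{align*}
(\eta^\pm_\xi,q^\pm_\xi)=\pm(\eta_\xi,q_\xi)\one_{\pm(w-\xi)>0}
\end{align*}
are uniform limits of pairs \eqref{eq:superpose}. They satisfy $\eta_\xi^\pm\ge0$ and $\eta^+_\xi\eta^-_\xi=0$, and $q^\pm_\xi/\eta_\xi^\pm$ is an average of values of $V$.

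Finally, every entropy with $\phi(0)=0$ and $\nabla\phi(0)=0$ can be written
\begin{align}\label{eq:represent}
\phi=\sum_{i=1,2}\Big(\int_{\xi>0}g_i(\xi)\,\eta^{+,i}_\xi\,d\xi+\int_{\xi<0}g_i(\xi)\,\eta^{-,i}_\xi\,d\xi\Big),\qquad|g_i|\lesssim\|\phi\|_{C^2}.
\end{align}
Indeed, if $g_i$ is the second derivative of $\phi$ along the $w_i$ axis, then the two sides agree on both axes.

We will use DiPerna's theorem \cite{diperna}, combined with Murat's lemma, in the following form. Suppose that a sequence takes values in $\mathcal V$, and that each of its entropy productions is the sum of a term converging in $H^{-1}_{loc}$ and a locally bounded sequence of measures. Then the sequence is precompact in $L^1_{loc}$.

A \emph{jump} is a triple $p=(u_-,u_+,\sigma)$ with $|u_\pm|\le d_0$, $|\sigma|\le S$ and $[f]=\sigma[u]$; we allow $u_-=u_+$. We set $U_p(y)=u_\pm$ for $\pm y>0$, and
\begin{align*}
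&\mathcal E(p)=[q]-\sigma[\eta],\qquad G_p(v)=f(v)-f(u_-)-\sigma(v-u_-),\\
&\mathcal C_p(W)=\frac14\int_\R\eta''(W)\,(G_p(W)-W')\cdot(G_p(W)-W')\,dy .
\end{align*}

\begin{lemma}\label{l:profile}
We have $|\mathcal E(p)|\approx|u_+-u_-|^3$. For every $\omega>0$ there are $L_0$ and a Borel map $p\mapsto W_p\in C^1(\R)$ such that $W_p=U_p$ for $|y|\ge L_0$, $|W_p|\le\max|u_\pm|+\omega$, $|W_p'|\le C$, and
\begin{align*}
\mathcal C_p(W_p)\le\mathcal E(p)_++\omega,\qquad\int\big(|W_p-U_p|^4+|W_p'|^2\big)\le C|\mathcal E(p)|+\omega .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:profile}]
If $u_-\neq u_+$, then $\sigma$ is within $O(d_0)$ of an eigenvalue of $Df(0)$. By the center manifold construction of viscous profiles \cite{majda-pego}, the equation $W'=G_p(W)$ has an invariant curve of bounded curvature through $u_-$ and $u_+$. On this curve it reduces to a scalar equation whose right-hand side is uniformly convex or concave. Hence, for one choice of sign, there is $W$ with
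\begin{align*}
W'=\pm G_p(W),\qquad W(-\infty)=u_-,\quad W(+\infty)=u_+,\qquad|W'|\approx|W-u_-|\,|W-u_+|.
\end{align*}
Along a curve of bounded curvature near $0$, the function $|W|^2$ is convex in arclength. So $|W|\le\max|u_\pm|$. If $W(0)$ is the midpoint of the arc, then $\int|W-U_p|^4\lesssim\int|W'|^2\approx|u_+-u_-|^3$.

The derivative of $\nabla\eta(W)\cdot G_p(W)-q(W)+\sigma\eta(W)$ is $\eta''(W)W'\cdot G_p(W)$. Therefore $\mathcal E(p)=\mp\int\eta''(W)W'\cdot W'$, and $\mathcal C_p(W)=\mathcal E(p)_+$ for either sign. If $u_-=u_+$ we take $W$ constant.

Cutting off the exponential tails of $W$ gives a function satisfying the inequalities strictly. For a nearby jump, add a smooth step that corrects the two end states. All the integrals are then over a fixed interval and depend continuously on the jump. We conclude by compactness of the set of jumps.
\end{proof}

\section{Traces and concentration}\label{s:structure}

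We start with the Liouville theorem.

\begin{lemma}\label{l:half}
Let $P=\{x>\sigma t\}$ and $|v|\le d_0$. Suppose that for every entropy pair there is a constant $F_\phi$ such that $\dv\big(\one_P\,(\phi,\psi)(v)\big)=F_\phi\,dt\llcorner\partial P$. Then $v$ is constant in $P$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:half}]
We pass to the frame moving at speed $\sigma$. For one family, say the second, the speeds $V_\xi-\sigma$ have a fixed sign and are bounded away from zero. Reversing time if necessary, assume that they are at least $c>0$.

Let $\mathbf a_\pm=(\eta_\xi^\pm,q^\pm_\xi-\sigma\eta^\pm_\xi)(v)$ for this family. These fields are divergence free and have constant boundary fluxes. So some nontrivial combination $\alpha_+\mathbf a_+-\alpha_-\mathbf a_-$ has a Lipschitz stream function $\Pi$ vanishing on $\partial P$. At each point at most one of $\mathbf a_\pm$ is nonzero, hence $\nabla\Pi\cdot(\mathbf a_++\mathbf a_-)=0$.

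The field $\min(\Pi^2,1)(\mathbf a_++\mathbf a_-)$ is thus divergence free, with zero boundary flux, nonnegative density and velocity at least $c$. Integrating over the triangles $\{0<x<c(t-t_1),\ t<t_2\}$ shows that it vanishes. Now $\nabla\Pi=0$ a.e.\ on $\{\Pi=0\}$ and on $\{\mathbf a_++\mathbf a_-=0\}$, so $\nabla\Pi=0$. It follows that $\mathbf a_+\equiv0$ or $\mathbf a_-\equiv0$. Since $\xi$ is arbitrary, $w_2(v)$ is a constant $\bar w$.

Every smooth function of $w_1$ is the restriction of an entropy to $\{w_2=\bar w\}$. Hence $\one_{w_1(v)>\xi}$ is transported at the constant speed $\lambda_1(\xi,\bar w)-\sigma$, with constant boundary flux. This speed is nonzero for all $\xi$ but one, and then $\one_{w_1(v)>\xi}$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}(i)]
A bounded field whose divergence is a measure has weak normal traces \cite{acm}. So there are bounded functions $F_\phi(t)$ with
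\begin{align*}
\dv\big(\one_{x>\gamma(t)}(\phi,\psi)(u)\big)=\one_{x>\gamma(t)}\,\mu_\phi+F_\phi\,dt\llcorner\Gamma .
\end{align*}
Almost every $t_0$ is a Lebesgue point of $\dot\gamma$ and of all the $F_\phi$, and satisfies $\nu(B_\rho(z_0)\setminus\Gamma)=o(\rho)$ at $z_0=(t_0,\gamma(t_0))$. By DiPerna's theorem, the functions $u(z_0+\rho\,\cdot)$ are precompact in $L^1_{loc}$. By Lemma~\ref{l:half}, each limit is constant in $\{x>\dot\gamma(t_0)t\}$.

Two such constants have the same fluxes $F_\phi(t_0)$. They form a jump with $\mathcal E=0$, so they coincide by Lemma~\ref{l:profile}. Thus $u$ has a one-sided approximate limit $u_+(t_0)$ at $z_0$, and likewise a limit $u_-(t_0)$. Integrating in $t_0$ gives the stated convergence, by dominated convergence. The formula for $\mu_\phi\llcorner\Gamma$ follows, and linear entropies give the Rankine--Hugoniot condition.
\end{proof}

Choose a countable union of graphs $\Sigma$ such that $\nu(\Gamma\setminus\Sigma)=0$ for every graph $\Gamma$. By part (i) and Lemma~\ref{l:profile}, $u_-=u_+$ a.e.\ on $\Gamma\setminus\Sigma$.

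\begin{lemma}\label{l:signs}
For each family and almost every $\xi$, the productions $\alpha$ and $\beta$ of $\eta^+_\xi$ and $\eta^-_\xi$ are Radon measures, and $|\alpha|+|\beta|\lesssim\nu$ outside $\Sigma$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:signs}]
Let $\phi^h_\xi$ be the mollification of $\eta_\xi^+$ in $\xi$ at scale $h$. If the levels $\xi_n$ are $2h$ apart, every sum $\sum\pm\phi^h_{\xi_n}$ has $C^2$ norm $O(1/h)$. By \eqref{eq:nu}, $\sum_n|\mu_{\phi^h_{\xi_n}}|\lesssim\nu/h$. Averaging over translations of the levels and using Fatou's lemma, we find that $\alpha$ is a Radon measure for a.e.\ $\xi$. So is $\beta=\alpha-\mu_{\eta_\xi}$.

Since $|\alpha-\beta|\lesssim\nu$, it suffices to show that $\alpha$ and $\beta$ have opposite signs outside $\Sigma$. By the symmetry $z\mapsto-z$, we need only prove that
\begin{align*}
m:=(\alpha_-\wedge\beta_-)\llcorner\Sigma^c
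\end{align*}
vanishes. This measure charges no graph, since $u$ has no jumps outside $\Sigma$. Write $a=\eta_\xi^+(u)$ and $b=\eta_\xi^-(u)$, and let $(a+b,j)$ be the sum of the two entropy fields.

\smallskip
\noindent\textbf{Step 1: Separating curves.} Let $(\rho_n,j_n)$ be a mollification of $(a+b,j)$, with $1/n$ added to the density. Given finitely many points at one time, the integral curves of $j_n/\rho_n$ through them converge, along a subsequence, to ordered graphs. Let $\gamma=\lim\gamma_n$ be one of these, and let $F_\pm$ be the values of $j-\dot\gamma(a+b)$ at the traces $u_\pm$.

There is no flux through $\gamma_n$, so $\dv(\one_{x>\gamma_n}(\rho_n,j_n))=\one_{x>\gamma_n}\dv(\rho_n,j_n)$. In the limit, the right-hand side becomes $\alpha+\beta$ multiplied by a function which is $1$ to the right of $\gamma$, $0$ to its left, and $\vartheta(t)\in[0,1]$ on $\gamma$. Comparing the parts on $\gamma$ gives $F_+=\vartheta(F_+-F_-)$. Hence $F_+F_-\le0$.

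On each side, the flux of $a$ or of $b$ equals either $F_\pm$ or $0$, because $ab=0$. Therefore any flux of $a$ or $b$ leaving the curve is at most $(F_+-F_-)_+$, which is the density of $(\alpha+\beta)_+$ on the curve.

\smallskip
\noindent\textbf{Step 2: Mass balance.} Let $T$ be a small trapezoid, with its base at a generic time and its sides moving inward at speed $S$. Given $\omega>0$, divide the base into finitely many intervals, each of type $a$ or $b$. Since $ab=0$, we can arrange that the integral of $b$ over the intervals of type $a$, plus that of $a$ over the intervals of type $b$, is at most $\omega$.

The curves of Step 1 issued from the endpoints divide $T$ into open zones. Neither $a$ nor $b$ enters through the sides of $T$. In a zone $Z$ of type $a$, the balance of $b\ge0$ bounds $\beta_-(Z)$ by the initial mass of $b$, plus $\beta_+(Z)$, plus the flux entering from the two curves. In a zone of type $b$ we bound $\alpha_-(Z)$ in the same way. Summing and letting $\omega\to0$, we get
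\begin{align*}
m(T)\le3(\alpha_++\beta_+)(T).
\end{align*}
Covering a compact set $K$ by small trapezoids with bounded overlap gives $m(K)\lesssim(\alpha_++\beta_+)(K)$. But $m$ is singular with respect to both $\alpha_+$ and $\beta_+$, so $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}(ii)]
Affine entropies have no production, so we may use \eqref{eq:represent}. Only levels $|\xi|\lesssim d_0$ contribute. Lemma~\ref{l:signs} then gives $|\mu_\phi|\le Cd_0\|\phi\|_{C^2}\,\nu$ outside $\Sigma$. If $Cd_0<1$, the minimality of $\nu$ forces $\nu(\Sigma^c)=0$.
\end{proof}

\section{The approximation estimate}\label{s:approx}

Let $u$ be a finite-entropy solution in an open set $U$, extended by $0$ to $\R^2$. For $0<\tau<1$ define
\begin{align}\label{eq:r}
r_\tau(z)=\sup\Big\{\rho\le\tau^{5/8}\ :\ \rho^2\min_{a\in\R^2}\int_{B_\rho(z)}|u-a|^4\le\tau^4\Big\}.
\end{align}
This function is $1$-Lipschitz, and $r_\tau\ge\tau$. Choose a maximal family of disjoint squares $B_{r_k/100}(z_k)$, where $r_k=r_\tau(z_k)$. The squares $B_{r_k/20}(z_k)$ cover the plane. The \emph{Whitney squares} $B_k=B_{r_k/10}(z_k)$ have bounded overlap, and neighboring ones have comparable sizes.

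Let $\chi_k$ be a standard partition of unity subordinate to them, and let $a_k$ be the mean of $u$ on $B_k$. Set
\begin{align*}
u^\tau=\sum_k\chi_ka_k,\qquad e_\tau=\frac{\tau^3}{r_\tau^4}+\frac{|u-u^\tau|^4}{\tau},\qquad e_\tau(A)=\int_Ae_\tau .
\end{align*}
The neighbors of $B_k$ lie in $B_{r_k}(z_k)$, so their means differ from $a_k$ by $O(\tau/r_k)$. Consequently
\begin{align}\label{eq:whitney}
|\nabla u^\tau|\lesssim\frac{\tau}{r_\tau^2},\qquad|\nabla^2u^\tau|\lesssim\frac\tau{r_\tau^3},\qquad e_\tau(B_k)\lesssim\frac{\tau^3}{r_k^2}.
\end{align}
In particular $\tau|\nabla u^\tau|^2\lesssim e_\tau$ and $\tau^{1/2}\le e_\tau\lesssim1/\tau$. This section proves the following estimate.

\begin{proposition}\label{p:approx}
Let $\Omega_1\Subset\Omega_2\Subset U$ be open. Then
\begin{align}\label{eq:total}
\limsup_{\tau\to0}e_\tau(\Omega_1)\lesssim\nu(\Omega_2).
\end{align}
If $\Gamma$ is a finite union of compact graphs, then
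\begin{align}\label{eq:tail}
\lim_{L\to\infty}\limsup_{\tau\to0}e_\tau\big(\Omega_1\cap\{\dist(\cdot,\Gamma)>L\tau\}\big)\lesssim\nu(\Omega_2\setminus\Gamma).
\end{align}
\end{proposition}

We first construct the tubes. Fix $\tau$ and a family $i$. Let $\Phi(t;z,y)$ be the position at time $t$ of the flow line of $\hat\lambda=\lambda_i(u^\tau)$ through $z+(0,y)$. For $z=(t_0,x_0)$ define
\begin{align*}
Q_R(z)=\{(t,\Phi(t;z,y)):\ |t-t_0|<R^2/\tau,\ |y|<R\},\qquad J=\partial_y\Phi,
\end{align*}
and write $cQ_R(z)=Q_{cR}(z)$. We select the radii by a stopping rule of critical radius type, as in \cite{shen}; see \cite{yang} for related cylinders in incompressible flows. Below, $\kappa$ is a small constant depending only on the system.

\begin{lemma}\label{l:tubes}
Let $m\ge e_\tau\,dz$ be a Radon measure on $\R^2$. There is a locally finite family of tubes $Q_j=Q_{R_j}(z_j)$ with the following properties.
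\begin{enumerate}
\item[(i)] $R_j\,m(Q_j)\le\kappa\tau^2$, and $Q_j$ has diameter $O(\tau^{1/4})$. The distance between two flow lines of $\overline{Q_j}$ varies by at most $R_j/10$. In $\frac34Q_j$ we have $|J-1|+R_j|\partial_yJ|\lesssim\sqrt\kappa$.
\item[(ii)] The tubes $\frac1{100}Q_j$ cover $\R^2$, and the tubes $\frac12Q_j$ have bounded overlap. So do the closed tubes $\overline{Q_j}$ whose radii lie in any one dyadic range.
\item[(iii)] For every finite set $\mathcal J$ of indices,
\begin{align*}
\sum_{j\in\mathcal J}\frac{\tau^2}{R_j}\le\frac C\kappa\,m\Big(\bigcup_{j\in\mathcal J}\overline{Q_j}\Big).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:tubes}]
\textbf{Step 1: Geometry.} Let $Q=Q_R(z)$ satisfy $R\,m(Q)\le\kappa\tau^2$, and let $\ell$ be the largest length of its time sections. Since $\tau|\partial_x\hat\lambda|^2\lesssim e_\tau$, the Cauchy--Schwarz inequality gives
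\begin{align*}
\int_Q|\partial_x\hat\lambda|\lesssim(\kappa R\ell)^{1/2}.
\end{align*}
This integral bounds the variation of the distance between two flow lines of $\overline Q$. Hence $\ell\le3R$, and the variation is at most $R/10$. From $e_\tau\ge\tau^{1/2}$ we then get $R\le\tau^{5/8}$, which bounds the diameter.

A flow line of $\frac34Q$ stays at horizontal distance at least $R/8$ from the sides of $Q$. Let $\tilde r=r_\tau/R$ along this line, and use the time variable $s=\tau t/R^2$. Since $r_\tau$ is $1$-Lipschitz,
\begin{align*}
\int\min(\tilde r,1)\,\tilde r^{-4}\,ds\lesssim\kappa,\qquad\text{and so}\qquad\int(\tilde r^{-2}+\tilde r^{-3})\,ds\lesssim\sqrt\kappa .
\end{align*}
Now $\log J=\int\partial_x\hat\lambda\,dt$, while $|\partial_x\hat\lambda|\lesssim\tau r_\tau^{-2}$ and $|\partial_x^2\hat\lambda|\lesssim\tau r_\tau^{-3}$. This gives the bounds on $J$.

\smallskip
\noindent\textbf{Step 2: Selection.} Let $R(z)$ be the largest $R$ with $R\,m(Q_R(z))\le\kappa\tau^2$. It is locally bounded below, and
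\begin{align}\label{eq:critical}
R(z)\,m\big(\overline{Q_{R(z)}(z)}\big)\ge\kappa\tau^2 .
\end{align}
If $z'\in Q_{R(z)/2}(z)$, Step 1 gives $Q_{R(z)/4}(z')\subset Q_{R(z)}(z)$, so $R(z')\ge R(z)/4$. Also $z\in Q_{R(z)}(z')$. Exchanging the roles of the two points then excludes $R(z')>4R(z)$.

Choose a maximal family of points $z_j$, with $R_j=R(z_j)$, such that the tubes $10^{-4}Q_j$ are disjoint. For any $z$, the tube $10^{-4}Q_{R(z)}(z)$ meets some $10^{-4}Q_j$. Then $R(z)\le16R_j$, and so $z\in\frac1{100}Q_j$.

Consider the closed tubes with $R_j\in[R,2R]$ that contain a point $z'$. They lie within horizontal distance $5R$ of the flow line through $z'$, and within time $8R^2/\tau$ of $z'$. This region has area $O(R^3/\tau)$, and it contains the disjoint tubes $10^{-4}Q_j$. So their number is bounded. Since $z'\in\frac12Q_j$ implies $R_j\approx R(z')$, this proves (ii).

\smallskip
\noindent\textbf{Step 3: Packing.} Run through $\mathcal J$ by increasing radius, and keep a closed tube when it is disjoint from those already kept. Every $\overline{Q_j}$ then meets a kept tube $\overline{Q_l}$ with $R_l\le R_j$.

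The time interval of $\overline{Q_j}$ contains an endpoint of that of $\overline{Q_l}$. Comparing widths at a common time, $\overline{Q_j}$ also contains the left, central or right flow line of $\overline{Q_l}$. So $\overline{Q_j}$ contains one of six points determined by $l$. By (ii), boundedly many $j$ in each dyadic range are attached to $l$. Their total contribution is $O(\tau^2/R_l)$, and we conclude by \eqref{eq:critical}.
\end{proof}

The next lemma says that in a tube with little entropy production, $w_i$ is close to a Lipschitz function. Nothing is claimed about the other invariant.

\begin{lemma}\label{l:improve}
For every $\omega>0$, the following holds if $\Lambda$ is large enough and $d_0$ is small enough. Let $Q=Q_R(z)\Subset U$ be a tube of the family $i$ with $R\,(e_\tau(Q)+\Lambda\nu(Q))\le\kappa\tau^2$. Then there is a function $\tilde w$ on $\frac1{20}Q$ such that
\begin{align*}
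|\partial_x\tilde w|\le\frac{8\tau}{R^2},\qquad\int_{\frac1{20}Q}|w_i(u)-\tilde w|^4\le\omega\,\frac{\tau^3}R .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:improve}]
Let $\delta=\tau/R$. If $\delta>1$ we take $\tilde w=0$, so assume $\delta\le1$. Let $\gamma$ be the central flow line, and use the coordinates
\begin{align*}
t=t_0+sR^2/\tau,\qquad x=\gamma(t)+Ry,\qquad(s,y)\in D=(-\tfrac12,\tfrac12)^2 .
\end{align*}
The bound on $e_\tau(Q)$ shows that $Z=|u-u^\tau(t,\gamma(t))|/\delta$ satisfies $\|Z\|_{L^2(D)}\lesssim\kappa^{1/4}$. For a level $\xi$ to be chosen, set
\begin{align*}
W=\frac{w_i(u)-\xi}\delta,\qquad\beta=\frac{V_\xi(u)-\dot\gamma}\delta .
\end{align*}
By \eqref{eq:Theta}, $|\beta|\lesssim Z+|W|$. For smooth $g$ with bounded derivative, define
\begin{align*}
\rho_g=\int_0^Wg(k)\,\Theta_{\xi+\delta k}\,dk,\qquad j_g=\int_0^Wg(k)\,\Theta_{\xi+\delta k}\,\frac{V_{\xi+\delta k}-\dot\gamma}\delta\,dk .
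\end{align*}
The last fraction equals $\beta+k(1+O(d_0))$. By \eqref{eq:superpose}, $\rho_g$ is an entropy of $C^2$ norm at most $C_g\delta^{-2}$. In the new coordinates, productions are divided by $R$, and $\nu(Q)/R\le\delta^2/\Lambda$. Hence, in total variation on $D$,
\begin{align}\label{eq:smallprod}
\|\partial_s\rho_g+\partial_yj_g\|\le\frac{C_g}\Lambda,\qquad\|\partial_s\Theta_\xi+\partial_y(\Theta_\xi\beta)\|\le\frac C\Lambda .
\end{align}

\smallskip
\noindent\textbf{Step 1: An $L^2$ bound.} Let $\zeta\ge0$ be a test function of $y$ with integral one, and let $M(s)=\int\zeta\rho_1\,dy$, where $\rho_1$ corresponds to $g=1$. By the intermediate value theorem we can choose $\xi$ so that $\int M\,ds=0$.

Up to an error $O(Z)$, $W$ depends only on $s$. Hence $\|W(s)\|_2\lesssim|M(s)|+\|Z(s)\|_2$. By \eqref{eq:smallprod}, $|M'|\lesssim M^2+\|Z(s)\|_2^2$ up to a measure of mass $O(1/\Lambda)$. Since $M$ has mean zero, it is $O(1/\Lambda)$ at some time. Starting from that time, a continuity argument gives $|M|\lesssim\sqrt\kappa+1/\Lambda$. For large $\Lambda$ we obtain
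\begin{align}\label{eq:L2}
\|W\|_{L^2(D)}+\|\beta\|_{L^2(D)}\lesssim\kappa^{1/4}.
\end{align}

We now argue by contradiction, along a sequence with $\Lambda\to\infty$ and $d_0\to0$. It suffices to show that a subsequence of $W$ converges in $L^4((-\frac1{15},\frac1{15})^2)$ to a function $W_\infty$ with $|\partial_yW_\infty|\le8$. We can then take $\tilde w=\xi+\delta W_\infty$.

\smallskip
\noindent\textbf{Step 2: Convergence in measure.} We have $\Theta\to1$ uniformly. By \eqref{eq:smallprod}, the weak $L^2$ limit $\beta_\infty$ of $\beta$ depends only on $s$. For $g\in C_c^\infty(\R)$ let $A_g(W)=\int_0^Wg$ and $B_g(W)=\int_0^Wkg(k)\,dk$. Then, with uniformly small errors,
\begin{align*}
\rho_g=A_g(W)+o(1),\qquad j_g=\beta\rho_g+B_g(W)+o(1).
\end{align*}

We use the div--curl lemma of \cite{cdm}. It applies to fields bounded in $L^2$ whose divergences converge in $W^{-1,1}$, provided that their determinant is equi-integrable. Here the determinants are bounded, because $\beta$ cancels. We denote weak limits by bars. The fields $(\Theta_\xi,\Theta_\xi\beta)$ and $(\rho_g,j_g)$ give
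\begin{align*}
\overline{j_g}=\beta_\infty\overline{A_g}+\overline{B_g}.
\end{align*}
Two fields $(\rho_g,j_g)$ and $(\rho_h,j_h)$ then give Tartar's relation \cite{tartar}
\begin{align*}
\overline{A_gB_h-A_hB_g}=\overline{A_g}\;\overline{B_h}-\overline{A_h}\;\overline{B_g}.
\end{align*}
If $\pi$ is the Young measure of $W$ at a point, this reads
\begin{align*}
\iint\Big(\int_a^b\!\!\int_a^bg(k)h(k')(k'-k)\,dk\,dk'\Big)\,d\pi(a)\,d\pi(b)=0 .
\end{align*}
Taking $g,h\ge0$, with the support of $g$ to the left of that of $h$, shows that $\pi$ is a Dirac mass. So $W\to W_\infty$ in measure.

After the shift $y\mapsto y-\int_0^s\beta_\infty$, which is small by \eqref{eq:L2}, the limit of \eqref{eq:smallprod} becomes
\begin{align*}
(\partial_s+k\partial_y)\one_{W_\infty>k}=0\qquad\text{for a.e. }k .
\end{align*}
Let $-1<k'<k<1$. Up to null sets, a line of speed $k$ on which $W_\infty>k$ cannot meet a line of speed $k'$ on which $W_\infty\le k'$. Two such lines through points of $(-\frac18,\frac18)^2$ do meet in the domain if $|y-y'|+|s-s'|<(k-k')/8$. So the truncation of $W_\infty$ at $\pm1$ is $8$-Lipschitz in each variable on that square. By \eqref{eq:L2} it is at most $\frac12$ in absolute value, if $\kappa$ is small. Undoing the shift,
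\begin{align*}
|W_\infty|\le\tfrac12\quad\text{and}\quad|\partial_yW_\infty|\le8\qquad\text{in }D_1=(-\tfrac1{10},\tfrac1{10})^2 .
\end{align*}

\smallskip
\noindent\textbf{Step 3: Convergence in $L^4$.} We use Varadhan's interaction estimate, in the spirit of \cite{golse-perthame}. For bounded, compactly supported fields $(\rho,j)$ and $(\rho',j')$ with $\rho,\rho'\ge0$,
\begin{align}\label{eq:varadhan}
\Big|\int(\rho j'-\rho'j)\Big|\le2\,\|\partial_s\rho+\partial_yj\|\;\|\partial_s\rho'+\partial_yj'\| .
\end{align}
To prove it, mollify and differentiate $\iint_{y<y'}\rho(s,y)\rho'(s,y')$ in $s$.

Let $0\le g\le1$, with $g=0$ for $k\le1$ and $g=1$ for $k\ge2$, and let $h(k)=kg(k)$. Symmetrizing the double integral in $(k,k')$ and using \eqref{eq:Theta}, we find
\begin{align*}
\rho_gj_h-\rho_hj_g\ge c\,(W-2)_+^4 .
\end{align*}
Take cutoffs $\zeta,\zeta_1\ge0$ with $\zeta_1=1$ on the support of $\zeta$, and apply \eqref{eq:varadhan} to $\zeta_1(\rho_g,j_g)$ and $\zeta^2(\rho_h,j_h)$. We have
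\begin{align*}
\rho_g+|j_g|\lesssim(|\beta|+|W|)\,W\one_{W>1},\qquad\rho_h+|j_h|\lesssim(|\beta|+|W|)\,W_+^2 .
\end{align*}
By \eqref{eq:smallprod} and \eqref{eq:L2}, the integral $I=\int\zeta^2(W-2)_+^4$ therefore satisfies
\begin{align}\label{eq:I}
I\le C_{\zeta,\zeta_1}\big(\Lambda^{-1}+\|W\one_{W>1}\|_{L^2(\operatorname{supp}\zeta_1)}\big)\big(1+I^{1/2}\big).
\end{align}
The negative values of $W$ are treated in the same way. So $W$ is bounded in $L^4_{loc}(D)$.

If now $\zeta_1$ is supported in $D_1$, this bound and Step 2 show that the first bracket in \eqref{eq:I} tends to zero. Hence $(|W|-2)_+\to0$ in $L^4_{loc}(D_1)$, and $W\to W_\infty$ in $L^4_{loc}(D_1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:approx}]
Let $\theta\in(0,1)$ be a small constant, chosen below, and let $\tau'=\theta\tau$. Fix $\Lambda$ and $d_0$ by Lemma~\ref{l:improve} with $\omega=\theta^2$. Apply Lemma~\ref{l:tubes} to both families, with $m=e_\tau\,dz+\Lambda\,\nu\llcorner\Omega_2$. The index $j$ now runs over the tubes of both families. All the sets considered below lie in a fixed compact subset of $\Omega_2$, and $\tau$ is small.

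\smallskip
\noindent\textbf{Step 1: From $\tau$ to $\tau'$.} Let $\mathcal B$ be a set of Whitney squares $B_k$ for the parameter $\tau'$, with union $A$. We claim that
\begin{align}\label{eq:onestep}
\sum_{\mathcal B}\frac{\tau'^3}{r_k^2}\le C\tau^{1/2}+C\theta\sum_{Q_j\cap A\ne\emptyset}\frac{\tau^2}{R_j},
\end{align}
where the second constant is independent of $\theta$ and $\Lambda$. The squares with $r_k=\tau'^{5/8}$ give the first term. We divide the others into two classes, using a small constant $c_1$.

In the first class, every point of $B_k$ lies in some tube $Q_j$ with $r_k\ge c_1\sqrt\theta R_j$. Then
\begin{align*}
\frac{\tau'^3}{r_k^2}\lesssim\int_{B_k}\frac{\tau'^3}{r_k^4}\le\frac\theta{c_1^4}\int_{B_k}\sum_j\frac{\tau^3}{R_j^4}\one_{Q_j}.
\end{align*}
Since $|Q_j|\lesssim R_j^3/\tau$, these squares satisfy \eqref{eq:onestep}.

In the second class, some point of $B_k$ lies, for each family, in a tube $\frac1{100}Q_j$ with $r_k<c_1\sqrt\theta R_j$. As $r_k\ge\theta\tau$, we also have $r_k<c_1^2R_j^2/\tau$. So $B=B_{r_k}(z_k)$ is contained in $\frac1{20}Q_j$ for both tubes.

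For any function $v(t)$,
\begin{align}\label{eq:timeosc}
\min_a\int_B|u-a|^4\lesssim\int_B|u-v(t)|^4 .
\end{align}
Indeed, by \eqref{eq:cl}, a smoothly weighted spatial mean of $u(t,\cdot)$ has time derivative at most $Cr_k^{-2}\int|u-v(t)|\,dx$.

The left-hand side of \eqref{eq:timeosc} equals $\tau'^4/r_k^2$, by \eqref{eq:r}. On each time section of $B$, the two functions $\tilde w_j$ of Lemma~\ref{l:improve} oscillate by at most $Cr_k\tau/R_j^2\le Cc_1^2\tau'/r_k$. For small $c_1$ this oscillation is absorbed, and we get
\begin{align*}
\frac{\tau'^4}{r_k^2}\lesssim\int_{B_{r_k}(z_k)}\ \sum_{Q_j\cap A\neq\emptyset}|w_{i(j)}(u)-\tilde w_j|^4\,\one_{\frac1{20}Q_j},
\end{align*}
where $i(j)$ is the family of $Q_j$.

A square $B_{r_l}(z_l)$ meets boundedly many squares $B_{r_k}(z_k)$ in each larger dyadic range. So the selection in Step 3 of Lemma~\ref{l:tubes} lets us sum these inequalities as if the squares were disjoint. The second class thus contributes at most $C\tau'^{-1}\sum\theta^2\tau^3/R_j$, which proves \eqref{eq:onestep}.

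We now fix $\theta$ small enough. By \eqref{eq:whitney}, \eqref{eq:onestep} and Lemma~\ref{l:tubes}(iii), we obtain
\begin{align}\label{eq:contract}
e_{\theta\tau}(A)\le\frac12(e_\tau+\Lambda\nu)(A^+)+C\tau^{1/2}
\end{align}
for any set $A$, where $A^+$ is its neighborhood of radius $C\tau^{1/4}$.

\smallskip
\noindent\textbf{Step 2: Proof of \eqref{eq:total}.} Fix a small $\tau_*$, write $\tau=\theta^n\tau_0$ with $\tau_0\in(\theta\tau_*,\tau_*]$, and iterate \eqref{eq:contract}. The successive enlargements add up to $O(\tau_*^{1/4})$, so the sets stay in a compact subset of $\Omega_2$. Since $e_{\tau_0}\lesssim1/\tau_*$, we get $e_\tau(\Omega_1)\le\Lambda\nu(\Omega_2)+o(1)$.

\smallskip
\noindent\textbf{Step 3: Proof of \eqref{eq:tail}.} Call $T(\Omega_1)$ the left-hand side of \eqref{eq:tail}. Let $N_\rho$ be the closed $\rho$-neighborhood of $\Gamma$, so that $|N_\rho|\le C_\Gamma\rho$ for $\rho\le1$. Given $L\ge1$, let $L'$ be large. Consider the Whitney squares for $\tau'$ that meet $\Omega_1\setminus N_{2L'\tau'}$.

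Those that also meet $N_{L'\tau'}$ have $r_k\gtrsim L'\tau'$. There are at most $C_\Gamma/r$ of them with $r_k\approx r$, so they contribute at most $C_\Gamma/L'^3$. We apply \eqref{eq:onestep} to the others.

A closed tube which meets one of these squares and also meets $N_{L\tau}$ has diameter at least $L'\tau'-L\tau$. If $L'$ is large enough, this forces $R_j\ge L\tau$. Such a tube covers an area at least $cR_j^2$ of $N_{CR_j}$. By Lemma~\ref{l:tubes}(ii), there are at most $C_\Gamma/R$ of them with $R_j\approx R$, so they contribute at most $C_\Gamma/L^2$.

The remaining tubes avoid $N_{L\tau}$, and we bound their sum by Lemma~\ref{l:tubes}(iii). Letting $\tau\to0$, then $L'\to\infty$ and $L\to\infty$, we find
\begin{align*}
T(\Omega_1)\le\tfrac12T(\Omega')+\tfrac\Lambda2\,\nu(\Omega_2\setminus\Gamma)\qquad\text{whenever }\Omega_1\Subset\Omega'\Subset\Omega_2 .
\end{align*}
We iterate this along an increasing sequence of open sets. Since $T$ is bounded by \eqref{eq:total}, the estimate \eqref{eq:tail} follows.
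\end{proof}

\section{The $\Gamma$-limit}\label{s:main}

We now take $\tau=\e$ and write $\hat u=u^\e$. The following lemma cancels the viscous flux of a rough perturbation $b$ by means of a small potential.

\begin{lemma}\label{l:corrector}
Let $b\in L^4(\R^2;\R^2)$ vanish outside a bounded set $A$, and let $\omega>0$. Let $A^+$ be the neighborhood of $A$ of radius $C\e^{1/4}$, and set
\begin{align*}
M=e_\e(A^+)+\frac{\|b\|_4^4}{\omega^4\e}.
\end{align*}
There are $Y$ and $\mathcal R$ such that
\begin{align*}
&\partial_tY+Df(\hat u)\,\partial_xY-\e\,\partial_x(\partial_xY+b)=\mathcal R,\\
&\|Y\|_\infty\lesssim\omega\e,\qquad\|\partial_xY\|_4^4\lesssim\omega^4\e M,\qquad\|\mathcal R\|_2^2\lesssim\omega^2\e M .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:corrector}]
Let $\mathbf r_i=\mathbf r_i(\hat u)$ be the unit eigenvectors of $Df(\hat u)$. Write $b=\sum b_i\mathbf r_i$, and look for $Y=\sum\phi_i\mathbf r_i$. It suffices to find scalar functions $\phi_i$ satisfying the first two bounds, and such that
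\begin{align}\label{eq:scalar}
\big\|\partial_t\phi_i+\lambda_i(\hat u)\partial_x\phi_i-\e\partial_x(\partial_x\phi_i+b_i)\big\|_2^2\lesssim\omega^2\e M .
\end{align}
Indeed, $\|\e/r_\e\|_{L^4(A^+)}^4\le\e M$. By \eqref{eq:whitney} and $r_\e\ge\e$, the derivatives of $\mathbf r_i$ contribute $O(\omega\e/r_\e)$ to $\partial_xY$, and at most
\begin{align*}
C\omega\frac{\e^2}{r_\e^2}+C\big(|\partial_x\phi_i|+|b|\big)\frac\e{r_\e}
\end{align*}
to $\mathcal R$. These terms obey the required bounds.

Apply Lemma~\ref{l:tubes} to the family $i$, with $m=(e_\e+\omega^{-4}\e^{-1}|b|^4)\,dz$, and keep the tubes that meet $A$. Split $b_i=\sum_jb^j$ into pieces with disjoint supports, with $b^j$ supported in $\frac1{100}Q_j$.

Fix $j$ and let $R=R_j$. Use the coordinates $(s,y)$ given by $t=t_j+sR^2/\e$ and $x=\Phi(t;z_j,Ry)$, and write $\phi=\e\varphi$, $b^j=(\e/R)\,b'$. Lemma~\ref{l:tubes}(i) gives $\|b'\|_4\lesssim\omega$. In $\frac34Q_j$ it also gives $|J-1|+|\partial_yJ|\lesssim\sqrt\kappa$ in these coordinates. The expression in \eqref{eq:scalar} becomes
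\begin{align}\label{eq:lagr}
\frac{\e^2}{R^2}\Big(\partial_s\varphi-J^{-1}\partial_y(J^{-1}\partial_y\varphi+b')\Big).
\end{align}

Set $J=1$ outside $\frac34Q_j$, and solve on $(-1,1)\times\R$, with zero initial value,
\begin{align*}
\partial_s\varphi-\partial_y^2\varphi=\partial_y\big((J^{-2}-1)\partial_y\varphi+J^{-1}b'\big).
\end{align*}
The operator $\partial_y^2(\partial_s-\partial_y^2)^{-1}$ is bounded on $L^4$ \cite[Chapter~IV]{lsu}. For small $\kappa$, a Neumann series therefore gives a solution with $\|\partial_y\varphi\|_4\lesssim\omega$. The $y$-derivative of the heat kernel belongs to $L^{4/3}((0,2)\times\R)$, so $\|\varphi\|_\infty\lesssim\omega$ as well. In $\frac34Q_j$, the bracket in \eqref{eq:lagr} equals $\partial_y(J^{-1})(J^{-1}\partial_y\varphi+b')$, which is $O(\omega)$ in $L^2$.

Multiply $\varphi$ by a fixed cutoff in $(s,y)$, supported in $\frac12Q_j$ and equal to $1$ on $\frac1{50}Q_j$. This adds terms which are again $O(\omega)$ in $L^2$. In the original variables, the resulting function $\phi^j$ satisfies
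\begin{align*}
|\phi^j|\lesssim\omega\e,\qquad\|\partial_x\phi^j\|_4^4\lesssim\omega^4\e\,\frac{\e^2}{R_j},
\end{align*}
and its error in \eqref{eq:scalar}, with $b^j$ in place of $b_i$, is $O(\omega^2\e\cdot\e^2/R_j)$. We set $\phi_i=\sum_j\phi^j$ and conclude by Lemma~\ref{l:tubes}(ii) and (iii).
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
Let $H_\e$ be controls whose cost is at most $E_\e(u_\e)+\e$. For every entropy,
\begin{align*}
\mu_\phi(u_\e)=\partial_x\big(\nabla\phi(u_\e)\cdot(\e\partial_xu_\e+H_\e)\big)-\phi''(u_\e)\,\partial_xu_\e\cdot(\e\partial_xu_\e+H_\e).
\end{align*}
Testing this for $\phi=\eta$ against the square of a cutoff shows that $\e|\partial_xu_\e|^2$ is bounded in $L^1_{loc}$. So the first term on the right tends to zero in $H^{-1}_{loc}$. The second is at most $C\|\phi\|_{C^2}(\e|\partial_xu_\e|^2+|H_\e|^2/\e)$ in absolute value.

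DiPerna's theorem gives compactness, and every limit is a weak solution satisfying \eqref{eq:nu}. For $\phi=\eta$, the second term is at most $\frac1{4\e}\eta''(u_\e)H_\e\cdot H_\e$. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
We may assume that $E_0(u)<\infty$ and $0\in\Omega$. For $a<1$, the dilation $u(a\,\cdot)$ is a finite-entropy solution in $U=\Omega/a\Supset\Omega$. Its positive production in $U$ is $\mu_+(\Omega)/a$, and it converges to $u$ in $L^1(\Omega)$ as $a\to1$.

By a diagonal argument, it is therefore enough to prove the following. Let $u$ be a finite-entropy solution in a convex open set $U\Supset\Omega$, with $d_1=\|u\|_\infty<d_0$. Then for every small $\omega>0$ there are $u_\e\in\mathcal X$ converging to $u$ in $L^1(\Omega)$, with
\begin{align}\label{eq:goal}
\limsup_{\e\to0}E_\e(u_\e)\le\mu_+(U)+C\omega^{1/4}.
\end{align}
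Fix open sets $\Omega\Subset\Omega_1\Subset\Omega_2\Subset U$. Constants may now depend on $\nu(\Omega_2)$, but not on $\omega$. Norms are taken over $\Omega_1$, and estimates are understood for small $\e$. Let $X$ be a Lipschitz potential, with $\partial_xX=u$ and $\partial_tX=-f(u)$.

\smallskip
\noindent\textbf{Step 1: Choice of shocks and profiles.} By Theorem~\ref{t:structure}(ii), there is a finite union $\Gamma\subset\Omega_2$ of disjoint compact graphs with $\nu(\Omega_2\setminus\Gamma)\le\omega^4$. To see this, take finitely many disjoint compact subsets of graphs carrying most of $\nu$, and cover each by short arcs. By Proposition~\ref{p:approx}, there is $L$ such that
\begin{align}\label{eq:offshock}
e_\e\big(\Omega_1\cap\{\dist(\cdot,\Gamma)>L\e\}\big)\le C\omega^4,
\end{align}
while $e_\e\le C$ in $L^1$ on a fixed neighborhood of $\overline{\Omega_1}$.

We describe the construction near one arc $\gamma\colon[t_1,t_2]\to\R$ of $\Gamma$. Integrals in $t$ are summed over the arcs. Let $p(t)=(u_-(t),u_+(t),\dot\gamma(t))$, and write $U_t$, $G_t$, $W_t$ for $U_{p(t)}$, $G_{p(t)}$, $W_{p(t)}$. We take the parameter in Lemma~\ref{l:profile} so small that its integral in $t$ is at most $\omega^4$, and that $|W_t|\le d_1+\omega$. Since $\int|\mathcal E(p)|\,dt\le C$,
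\begin{align}\label{eq:profiles}
\int\mathcal C_{p(t)}(W_t)\,dt\le\mu_+(\Gamma)+\omega^4,\qquad\iint\big(|W_t-U_t|^4+|W_t'|^2\big)\,dy\,dt\le C .
\end{align}

The function $\Psi_t(y)=\int_0^y(W_t-U_t)$ is bounded by $CL_0$, and is locally constant for $|y|\ge L_0$. Choose a cutoff $0\le\chi\le1$ of compact support, equal to $1$ for $|y|\le L_0+(1+S)L$, and varying slowly as a function of $\log|y|$. We can arrange that
\begin{align*}
|y\chi'|\le\omega,\qquad|\chi'\Psi_t|+|\chi''\Psi_t|\le\omega,\qquad(1+L_0)^2\iint\big(|\chi'|^2+|\chi''|^2\big)\,dy\,dt\le\omega^4 .
\end{align*}
Set
\begin{align*}
\tilde W_t=U_t+(\chi\Psi_t)'=W_t+\chi'\Psi_t .
\end{align*}

\smallskip
\noindent\textbf{Step 2: Inserting the profiles.} Let $y=(x-\gamma(t))/\e$. The \emph{strip} of the arc is the set where $t\in[t_1,t_2]$ and $y\in\operatorname{supp}\chi$. The strips of different arcs are disjoint for small $\e$.

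Let $W^\e(t,y)$ be the mollification of $W_t(y)$ in $t$ at scale $\sqrt\e$. Let $\zeta_\e(t)$ be a cutoff supported in $[t_1,t_2]$, equal to $1$ at distance $\sqrt\e$ from the endpoints, with $|\zeta_\e'|\lesssim\e^{-1/2}$. In each strip define
\begin{align*}
X^*=X+\zeta_\e(t)\chi(y)\Big(X(t,\gamma(t))+\e\int_0^yW^\e(t,y')\,dy'-X(t,x)\Big),
\end{align*}
and let $X^*=X$ elsewhere. Put $u^*=\partial_xX^*$ and $F=\partial_tX^*+f(u^*)$. Outside the strips, $u^*=u$ and $F=0$.

Up to an error $O(|y\chi'|)$, $u^*$ is a convex combination of $u$ and $W^\e$. Hence $|u^*|\le d_1+C\omega$.

By Theorem~\ref{t:structure}(i), $u\to U_t$ in the variables $(t,y)$, and $\frac d{dt}X(t,\gamma(t))=\dot\gamma u_\pm-f(u_\pm)$. The bracket defining $X^*$, divided by $\e$, converges to $\Psi_t$. Differentiating $X^*$, we find that
\begin{align}\label{eq:twoscale}
u^*\to\tilde W_t,\qquad F\to f(\tilde W_t)-f(U_t)-\dot\gamma(\tilde W_t-U_t)=G_t(\tilde W_t)
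\end{align}
in $L^4(dt\,dy)$. The terms containing $\zeta_\e'$ and $\partial_tW^\e$ are $O(\sqrt\e)$.

Next define
\begin{align*}
\bar u=(1-\chi)\hat u+\chi W_t+\chi'\Psi_t,\qquad h=G_t(\tilde W_t)-\tilde W_t'
\end{align*}
in the strips, and $\bar u=\hat u$, $h=0$ elsewhere. Let $b=u^*-\bar u$. In the strips,
\begin{align*}
b&=(1-\chi)(u-\hat u)+o(1)\quad\text{in }L^4(dt\,dy),\\
\e\partial_x\bar u&=(1-\chi)\,\e\partial_x\hat u+\chi'(U_t-\hat u)+\tilde W_t' .
\end{align*}
Apart from a set of area $O(\e^2)$ near the endpoints, the $L\e$-neighborhood of $\Gamma$ lies in the part of the strips where $\chi=1$. Since $e_\e\lesssim1/\e$, that set is negligible. So \eqref{eq:offshock} and \eqref{eq:twoscale} give
\begin{align}\label{eq:small}
\|b\|_4^4\le C\omega^4\e,\qquad\|F-\e\partial_x\bar u-h\|_2^2\le C\omega^4\e .
\end{align}
From \eqref{eq:profiles} we also get
\begin{align}\label{eq:bounded}
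\|\bar u-\hat u\|_4^4+\e^2\|\partial_x\bar u\|_2^2+\|h\|_2^2\le C\e,\qquad|h|\le C .
\end{align}
Where $\chi=1$ we have $\bar u=\tilde W_t=W_t$, and elsewhere $|h|\lesssim|\chi'\Psi_t|+|\chi''\Psi_t|$. Therefore
\begin{align}\label{eq:maincost}
\frac1{4\e}\int\eta''(\bar u)\,h\cdot h\le\mu_+(\Gamma)+C\omega^4 .
\end{align}

\smallskip
\noindent\textbf{Step 3: The recovery sequence.} Apply Lemma~\ref{l:corrector} to $b\one_{\Omega_1}$. By \eqref{eq:small} we have $M\le C$, so
\begin{align}\label{eq:Y}
|Y|\le C\omega\e,\qquad\|\partial_xY\|_4^4\le C\omega^4\e,\qquad\|\mathcal R\|_2^2\le C\omega^2\e .
\end{align}
Let $\varrho\ge0$ be a standard mollifier in $x$ at scale $\ell=\sqrt\omega\,\e$. In $\Omega$, define
\begin{align*}
u_\e=(u^*+\partial_xY)*\varrho,\qquad H=\partial_t(X^*+Y)*\varrho+f(u_\e)-\e\partial_xu_\e .
\end{align*}
Since $|\partial_xY*\varrho|\le C\omega\e/\ell$, we have $|u_\e|\le d_1+C\sqrt\omega$. So $u_\e\in\mathcal X$ for small $\omega$, and $H$ is an admissible control in \eqref{eq:Ee}. The equations for $X^*$ and $Y$ give
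\begin{align*}
H&=h*\varrho+(F-\e\partial_x\bar u-h+\mathcal R)*\varrho+N,\\
N&=f(u_\e)-\big(f(u^*)+Df(\hat u)\partial_xY\big)*\varrho .
\end{align*}

\smallskip
\noindent\textbf{Step 4: The cost.} For $|x'|\le\ell$, let $D_{x'}(t,x)=\bar u(t,x-x')-\bar u(t,x)$. As $\bar u$ is bounded, \eqref{eq:bounded} gives, with norms over $\Omega$,
\begin{align*}
\|D_{x'}\|_4^4\le C\|D_{x'}\|_2^2\le C\omega\e .
\end{align*}
Together with \eqref{eq:small} and \eqref{eq:Y}, this yields
\begin{align}\label{eq:close}
\|u_\e-\bar u(\cdot,\cdot-x')\|_{L^4(\Omega)}^4\le C\omega\e .
\end{align}
In particular $\|u_\e-u\|_{L^4(\Omega)}^4\le C\e$, so $u_\e\to u$.

To estimate $N$ at a point, expand $f$ and $Df$ around the value of $\bar u$ at that point. The affine terms cancel. With $K=\sup_{x'}\|D_{x'}\|_4$, we are left with
\begin{align*}
\|N\|_{L^2(\Omega)}\lesssim\|b\|_4^2+K^2+\|\partial_xY\|_4^2+\big(\|\hat u-\bar u\|_4+K\big)\|\partial_xY\|_4\le C\sqrt{\omega\e}.
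\end{align*}
Hence $\|H-h*\varrho\|_{L^2(\Omega)}^2\le C\omega\e$.

By \eqref{eq:bounded}, $\|h\|_{8/3}^2\le C\e^{3/4}$. Jensen's inequality, H\"older's inequality and \eqref{eq:close} then give
\begin{align*}
\int_\Omega\eta''(u_\e)(h*\varrho)\cdot(h*\varrho)\le\int\eta''(\bar u)\,h\cdot h+C(\omega\e)^{1/4}\e^{3/4}.
\end{align*}
Combining the last two estimates with \eqref{eq:maincost} and $\|h\|_2^2\le C\e$, we obtain \eqref{eq:goal}.
\end{proof}

\end{document}
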